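\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{satz}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{df}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OOO}{\mathcal{O}}
\newcommand{\Gm}{\hat{\mathbb{G}}_m}
\newcommand{\hot}{\mathbin{\hat\otimes}}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}

\title{The Mordell-Lang Problem for $p$-Divisible Groups in Characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the analogue of the Mordell-Lang conjecture, with division
points, for formal subvarieties of connected $p$-divisible groups over
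$\FF_q[[t]]$. For constant groups we describe the intersections by
Frobenius orbits.
\end{abstract}

\section*{Introduction}

This paper studies which formal subvarieties of a $p$-divisible group in
characteristic $p$ can meet a $\ZZ_p$-module of finite rank in a dense set.

We first make the question precise. Let $K_0=\FF_q((t))$, and let $C$ be
the completion of an algebraic closure $\bar K_0$, with valuation
$v:C^\times\to\QQ$ and valuation ring $O_C$. We put
\[
k=\bar\FF_q,\qquad R=k[[t]],\qquad K=k((t)),
\]
and we denote by $\bar K$ the algebraic closure of $K$ in $C$. A finite
extension of $K$ is again a field of Laurent series over $k$. When we
enlarge $K$ we keep the letters $K$, $R$ and $t$.

Let $G$ be a connected $p$-divisible group over $\FF_q[[t]]$, that is, a
commutative formal group law in variables $x=(x_1,\ldots,x_d)$ for which
multiplication by $p$ is finite. For $L\subset C$ let $G(L)$ be the set of
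$d$-tuples in $L$ of positive valuation. Then $G(\bar K_0)$ is a
$\ZZ_p$-module. A submodule $\Gamma$ has \emph{finite rank} if
$\Gamma\otimes\QQ$ has finite dimension over $\QQ_p$. The basic example
is the set of all $p$-power division points of a finitely generated
$\ZZ_p$-module. Such points have unbounded inseparable degree in general.

The zero sets of ideals of the noetherian ring $\bar K\otimes_RR[[x]]$ are
the closed sets of a topology on $G(\bar K)$. An irreducible closed set
will be called a \emph{subvariety}. Neither $G$ nor the subvariety is
assumed to be algebraisable.

\subsubsection*{Subvarieties with many points of $\Gamma$}

Dense intersections arise from subgroups. They also arise from
subvarieties defined over a finite field, since these are stable under
Frobenius. Our main result says that subgroups and constant subvarieties
account for all dense intersections.

\begin{satz}\label{Th1}
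Let $\Gamma\subset G(\bar K_0)$ be a $\ZZ_p$-submodule of finite rank, and
let $X\subset G(\bar K)$ be a subvariety in which $X\cap\Gamma$ is dense.
After a finite extension of $K$ there are connected $p$-divisible groups
$G'$ over $R$ and $H$ over $k$, homomorphisms
\[
G_R\xrightarrow{\;\pi\;}G'\xleftarrow{\;h\;}H_R
\]
with $\pi$ faithfully flat and $h$ finite, an integral closed formal
subscheme $Z\subset H$ over $k$, and a point $\gamma\in G(\bar K)$ such that
\[
X=\gamma+\pi^{-1}\bigl(h(Z(\bar K))\bigr).
\]
\end{satz}

The proof is completed in section \ref{Se:proof}. Theorem \ref{Th1} applies
to each irreducible component of the closure of a subset of $\Gamma$. For
example, a formal curve which is not of the above form contains only
finitely many points of $\Gamma$, whatever the rank of $\Gamma$ may be.

For algebraic subvarieties of semiabelian varieties and abstract groups of
finite rank, the corresponding statement was conjectured by Abramovich and
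Voloch \cite{AV}. Hrushovski \cite{Hr} proved it for division points of
order prime to $p$; see also \cite{Ro}. Ghioca and Moosa \cite{GM} treated
all division points in semiabelian varieties over finite fields. For formal
subvarieties the earlier results known to us concern torsion points in
characteristic zero \cite{Mo,Se} and subvarieties over $k$ with many
symmetries \cite{Ch}. As far as we know, the problem answered by Theorem
\ref{Th1} was open even for $G=\Gm^d$.

\subsubsection*{Frobenius orbits}

It remains to describe the intersections in a constant group. Let $\sigma$
be a continuous automorphism of $C$ over $K_0$ which induces $c\mapsto c^q$
on $k$. Then
\begin{equation}\label{Eq:theta}
\theta(c)=\sigma^{-1}(c)^q
\end{equation}
is a $k$-linear automorphism of $C$ with $v(\theta c)=q\,v(c)$ which
preserves $\bar K$. If $H$ is a connected $p$-divisible group over $k$,
then $H(C)$ is a $\QQ_p$-vector space on which $\theta$ acts linearly. We
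call a subspace $V\subset H(C)$ \emph{stable} if it has finite dimension
and is preserved by $\theta$ and by $\End(H)$.

\begin{satz}\label{Th2}
Let $V\subset H(C)$ be a stable subspace, and let $X\subset H(C)$ be the
zero set of an ideal of $R[[x]]$. Then $X\cap V$ is a finite union of sets
\begin{equation}\label{Eq:Fset}
\{\delta+\theta^{n_1}u_1+\ldots+\theta^{n_s}u_s+w\mid
n_j\in\ZZ,\ w\in V\cap H'(C)\},
\end{equation}
where $\delta,u_1,\ldots,u_s\in V$ and where $H'\subset H$ is a
$p$-divisible subgroup.
\end{satz}

This follows from Proposition \ref{Pr:blocks}. As an example let
$H=\Gm^d$ and $V=U^d$, where $U$ is the group of all products
$u_1^{a_1}\cdots u_r^{a_r}$ with $a_j\in\QQ_p$, for given
$u_j\in1+t\FF_q[[t]]$. Here $\theta$ is the $q$-th power map on $V$. The
sets \eqref{Eq:Fset} are the analogues of the $F$-sets of Moosa and
Scanlon \cite{MS}.

\subsubsection*{Further remarks}

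1) Theorem \ref{Th1} fails over $\ZZ_p$. Every smooth formal curve in
$\Gm^2$ over $\ZZ_p$ meets the finitely generated $\ZZ_p$-module
$(1+p\ZZ_p)^2$ in a dense set.

\medskip
2) We use the standard identification of the universal cover of $G$ with
that of its special fibre, which comes from Drinfeld's rigidity lemma; see
\cite[1.1]{Ka} and \cite[3.1]{SW}. It is given by a power series $\psi$
whose truncations modulo $t^N$ have bounded inseparable degree. The growth
of this degree is what detects constant subgroups (Proposition
\ref{Pr:const}). The differentiation argument in section \ref{Se:fg} goes
back to \cite{AV}; compare \cite{Ro}. Variables are separated by large
powers of Frobenius also in \cite{Ch} and \cite{GM}, and the use of
ultrapowers for points close to a subvariety is borrowed from \cite{Sc}.

\medskip
3) The finiteness of the residue field of $K_0$ is needed for
\eqref{Eq:theta}. We do not treat other residue fields, and we make no
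claim about the global conjecture of \cite{AV}.

\tableofcontents

\section{Formal subschemes and the universal cover}

From now on $G=\Spf R[[x]]$ is a connected $p$-divisible group over $R$,
and $G_0=\Spf k[[x]]$ is its special fibre. For a point $y$ we write
$v(y)$ for the least valuation of its coordinates. We use Dieudonn\'e
theory over $k$ as in \cite{De}. In particular a reduced closed subgroup of
$G_0$ is a $p$-divisible group, and it has a complement up to isogeny.

\subsection{Stabilisers}

By a \emph{formal subscheme} of $G$ we mean $X=\Spf\OOO(X)$ where
$\OOO(X)=R[[x]]/I$ has no $t$-torsion. Lifting a topological basis modulo
$t$ gives $\OOO(X)=\prod_\alpha Re_\alpha$.

The ring $\bar K\otimes_RR[[x]]$ is noetherian. Indeed, after scaling and a
change of variables the Weierstrass preparation theorem applies to any
non-zero element, and one concludes by induction on $d$. Hence if $K$ is
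large enough, a given ideal of this ring comes from a formal subscheme over
$R$, whose formation commutes with further finite extensions of $K$.

We say that $X$ has \emph{trivial stabiliser} if $0$ is the only flat closed
subgroup $S\subset G$ with $S+X\subset X$.

\begin{lemma}\label{Le:stab}
Let $X\subset G$ be a non-empty formal subscheme with ideal $I$.

\smallskip\noindent
(a) There are a faithfully flat homomorphism of connected $p$-divisible
groups $\pi:G\to G'$ and a formal subscheme $X'\subset G'$ with trivial
stabiliser such that $X=\pi^{-1}(X')$.

\smallskip\noindent
(b) If $X$ has trivial stabiliser, then no non-zero invariant derivation
$w\in\Lie G$ satisfies $w(I)\subset I$.
\end{lemma}

\begin{proof}
For $f\in I$ we write $f(x+y)=\sum e_\alpha f_\alpha(y)$ in
$\OOO(X)[[y]]$. The $f_\alpha$ define the stabiliser of $X$. It is a closed
submonoid, hence a subgroup because $-1$ is a $p$-adic limit of positive
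integers. Dividing its ring by the $t$-torsion gives the largest flat
closed subgroup $S$ which stabilises $X$.

By \cite[VII$_B$, 2.4]{SGA3} the quotient $G'=G/S$ exists as a topologically
flat formal group, and $G\to G'$ is a topologically flat $S$-torsor. The
special fibre of $G'$ is a quotient of $G_0$, so it is $p$-divisible.
Therefore $G'$ is a connected $p$-divisible group. The subscheme $X$
descends to $X'\subset G'$. The inverse image of a flat subgroup which
stabilises $X'$ is flat and stabilises $X$, so it equals $S$. This proves (a).

The $w$ with $w(I)\subset I$ form a $p$-Lie subalgebra of $\Lie G$ which is
a direct summand. It is the Lie algebra of a finite flat subgroup of
height one which stabilises $X$ \cite[VII$_A$, \S7]{SGA3}. This gives (b).
\end{proof}

We note that $\pi$ is surjective on $\bar K$-points since its fibres are flat.

\subsection{The series $\psi$}

Let $\eta$ be the height of $G$. Since $G_0[p]$ lies in the kernel of the
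$\eta$-th iterate of Frobenius, the inverse of $[p]_{G_0}$ is given by series in
$k[[x^{1/p^\eta}]]$. Thus $G_0(C)$ is a Hausdorff topological
$\QQ_p$-vector space. The series $[p]_G$ involves only the $x_j^p$.
Therefore it turns a congruence modulo $t^N$ into a congruence modulo
$t^{pN}$. Since the group laws of $G$ and $G_0$ agree modulo $t$, the limit
\[
\psi=\lim_n\,[p^n]_G\circ[p^{-n}]_{G_0}
\quad\text{in}\quad \bigl(k[[x]]^\perf[[t]]\bigr)^d
\]
exists, and it agrees with its $n$-th term modulo $t^{p^n}$. Here
$A^\perf=\bigcup_eA^{1/p^e}$. In particular:
\begin{equation}\label{Eq:growth}
\psi\bmod t^{p^n}\ \text{ has coefficients in }\ k[[x^{1/p^{\eta n}}]].
\end{equation}
The same congruences show that $\psi(x)\equiv x$ modulo $t$, that $\psi$
takes the group law of $G_0$ to that of $G$, and that $\psi$ is functorial
in $G$. We obtain a continuous $\ZZ_p$-linear map $\psi:G_0(C)\to G(C)$,
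which does not change when $K$ is enlarged. The map
\begin{equation}\label{Eq:cover}
G_0(C)\to\varprojlim\nolimits_pG(C),\qquad x\mapsto(\psi(p^{-n}x))_n
\end{equation}
is bijective, with inverse $(y_n)\mapsto\lim\,[p^n]_{G_0}(y_n)$. Hence
$\psi$ is surjective, and its kernel is a finitely generated $\ZZ_p$-module.

\begin{df}
A subgroup $\Gamma\subset G(\bar K)$ is admissible if $\Gamma=\psi(V)$ for
a $\QQ_p$-subspace $V$ of a stable subspace $V^+\subset G_0(C)$.
\end{df}

Since $\theta$ commutes with all homomorphisms over $k$, a
finite-dimensional subspace preserved by $\theta$ generates a stable
subspace under $\End(G_0)$. It follows that the image of an admissible
subgroup under a homomorphism $G\to G'$ is admissible.

\begin{lemma}\label{Le:adm}
After a finite extension of $K_0$, the module $\Gamma$ of Theorem
\ref{Th1} lies in an admissible subgroup.
\end{lemma}

\begin{proof}
We may assume that $\Gamma$ consists of all division points of a finitely
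generated submodule of $G(K_0)$. Then $V=\psi^{-1}(\Gamma)$ is a
$\QQ_p$-vector space of finite dimension preserved by $\sigma$. The same
holds for $V^+=\End(G_0)\cdot V$. As $G_0$ is defined over $\FF_q$, the map
$x\mapsto x^q$ lies in $\End(G_0)$. Thus $V^+$ is stable.
\end{proof}

\section{Frobenius expansions}

We fix a set with an ultrafilter. A \emph{family} is a function on this set.
Relations between families are meant to hold almost everywhere, and limits
are taken along the ultrafilter. A family in a finite-dimensional
$\QQ_p$-vector space is \emph{bounded} if it lies in a lattice; then it has
a limit. We write $\ZZ^*$, $\QQ^*$ and $C^*$ for the ultrapowers.

A \emph{scale} is an element of the ordered set $\ZZ^*/\ZZ$. For a set
$\Sigma$ of scales let $Q_\Sigma\subset\QQ^*$ be the $\QQ$-vector space
generated by the $q^a$ with $a+\ZZ\in\Sigma$. We write $\Sigma<\Sigma'$ if
this inequality holds elementwise. In that case every positive element of
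$Q_{\Sigma'}$ exceeds every element of $Q_\Sigma$.

For a family $z$ of tuples of positive valuation let $A_z$ be the image of
the evaluation map $k[[x]]\to C^*$. It is a complete local domain, and we
call $\Spf A_z$ the \emph{locus} of $z$.

\begin{df}
The family $z$ is of type $\Sigma$ if all non-zero $f,g\in A_z$ satisfy:
\begin{enumerate}
\item[(i)] $v(f)\in Q_\Sigma$;
\item[(ii)] if $v(f)=v(g)$, then $v(f-cg)>v(f)$ for some $c\in k$.
\end{enumerate}
It is a Gauss family if it is of type $\Sigma$ for some $\Sigma<\{0\}$.
\end{df}

For a fixed tuple $u$ and $a\in\ZZ^*$ we have
$f(\theta^au)=\theta^af(u)$. So $\theta^au$ has the same locus as $u$, and
it is of type $\{a\}$ because $k$ is the residue field of $C$.

\begin{lemma}\label{Le:indep}
Let $z$ and $z'$ be of types $\Sigma<\Sigma'$. Then the pair $(z,z')$ is of
type $\Sigma\cup\Sigma'$, and $A_{(z,z')}=A_z\hot_kA_{z'}$.
\end{lemma}

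\begin{proof}
Let $f=\sum e_\alpha\otimes f_\alpha$ be a non-zero element of
$A_z\hot A_{z'}$, where $(e_\alpha)$ is a topological basis of $A_z$. The
ideal $J$ generated by the $f_\alpha$ is finitely generated, so one of the
$f_\alpha$, say $g$, has the least valuation in $J$. By (ii) we have
$J=kg\oplus J^+$, where $J^+\subset J$ is the ideal of elements of larger
valuation. If $g_1,\ldots,g_r$ generate $J^+$ we obtain
\[
f=b\otimes g+\sum b_jg_j,\qquad 0\ne b\in A_z,\quad b_j\in A_z\hot A_{z'}.
\]
Here $v(g_j)-v(g)$ is a positive element of $Q_{\Sigma'}$, so it exceeds
$v(b)$. Thus $f(z,z')$ equals $bg$ up to a term of larger valuation. All
assertions follow from this and from $Q_\Sigma\cap Q_{\Sigma'}=0$.
\end{proof}

\subsection{Decomposition of a family}

\begin{prop}\label{Pr:blocks}
Let $H$ be a connected $p$-divisible group over $k$, and let $x$ be a family
in a stable subspace $V\subset H(C)$. Then $x=x_1+\ldots+x_s$ for families
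$x_j$ in $V$ of types $\Sigma_1<\ldots<\Sigma_s$, each of which has one of the
following forms:
\begin{enumerate}
\item[(a)] $x_j=\theta^au$ with $u\in V$ and $a\in\ZZ^*$, and $\Sigma_j=\{a\}$;
\item[(b)] the locus of $x_j$ is a $p$-divisible subgroup of $H$, and
$\Sigma_j<\{0\}$ or $\Sigma_j>\{0\}$.
\end{enumerate}
\end{prop}

\begin{proof}
For $x\ne0$ we call the class of $\lfloor\log_qv(x)\rfloor$ the scale of
$x$. The family $0$ has scale $\infty$. We prove by induction on $\dim H$
that there is a decomposition in which all scales are at least that of $x$.

The set $\{u\in V\mid v(u)\ge1\}$ is an open $\ZZ_p$-submodule. It contains
no line since $v(pu)\ge p\,v(u)$, so it is a lattice. Let $x\neq0$ and
$a_1=\lfloor\log_qv(x)\rfloor$. Then $\theta^{-a_1}x$ lies in the compact
set $\{1\le v<q\}$ and has a limit $u_1\ne0$. The scale of
$x-\theta^{a_1}u_1$ is larger than that of $a_1$. By iteration we obtain
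$u_i\in V\setminus\{0\}$ and $a_i\in\ZZ^*$ of strictly increasing scales
such that
\[
r_n=x-\sum_{i\le n}\theta^{a_i}u_i
\]
has larger scale than $a_n$. If some $r_n$ is zero we are done.

Otherwise let $Y_i$ be the locus of $u_i$, and let $H_{m,n}$ be the locus of
$s_{m,n}=\sum_{i=m}^n\theta^{a_i}u_i$. By Lemma \ref{Le:indep}, $H_{m,n}$ is
the schematic image of the sum map $Y_m\times\ldots\times Y_n\to H$. These
subschemes are integral, and they increase with $n$ because $0\in Y_i$. By
dimension they become equal to some $H_m$. The $H_m$ decrease, so they
equal a fixed $H'\ne0$ for large $m$. We fix such an $m$, so large that the
scales of the $a_i$ with $i\ge m$ are all negative or all positive. Let
$\Sigma$ be the set of these scales. For suitable $n<n'$ we have
$H'=H_{m,n}=H_{n+1,n'}=H_{m,n'}$. Hence $H'$ is closed under addition, and
so it is a $p$-divisible subgroup.

Let $H''$ be a complement of $H'$ up to isogeny. We write $r_{m-1}=x'+x''$
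with $x'$ in $V\cap H'(C)$ and $x''$ in $V\cap H''(C)$. The two projections
are continuous and commute with $\theta$, so they do not lower scales. Since
$u_i\in H'(C)$ for $i\ge m$, the projections of $r_n$ are $x'-s_{m,n}$ and
$x''$. Thus the scale of $x''$ exceeds $\Sigma$. If $n$ is large and $f$ is
a non-zero function on $H'$, then $v(f(s_{m,n}))$ is at most a constant
multiple of $q^{a_n}$. Hence $f(x')$ equals $f(s_{m,n})$ up to a term of
larger valuation. So $x'$ is of type $\Sigma$ with locus $H'$. We conclude
by applying the induction hypothesis to $x''$ in $H''$.
\end{proof}

Collecting the terms of negative scale, we obtain from Lemma \ref{Le:indep}:

\begin{cor}\label{Co:gauss}
A family in a stable subspace $V$ is the sum of a Gauss family in $V$ and a
bounded family in $V$.\qed
\end{cor}

\begin{proof}[Proof of Theorem \ref{Th2}]
If $X\cap V$ is not covered by finitely many of its subsets of the form
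\eqref{Eq:Fset}, it carries an ultrafilter which contains none of them. We
decompose the tautological family $x$ by Proposition \ref{Pr:blocks}. Let
$\delta\in V$ be the term of type $\{0\}$, or zero if there is none, and let
$Y_1,\ldots,Y_r$ be the loci of the other terms. The fixed tuple $(t,\delta)$
is of type $\{0\}$. By Lemma \ref{Le:indep}, an equation $f(t,x)=0$ holds
identically on the product of the locus of $(t,\delta)$ and the $Y_j$. Thus
\[
\delta+Y_1(C)+\ldots+Y_r(C)\subset X.
\]
In case (a), $Y_j(C)$ contains $\theta^nu$ for all $n\in\ZZ$. Let $H'$ be the
sum of the $Y_j$ in case (b). We get a set \eqref{Eq:Fset} which lies in
$X\cap V$ and belongs to the ultrafilter, a contradiction.
\end{proof}

\subsection{Limit ideals}

Let $Z=\Spf A\subset G_0$ be integral and closed, and let $\gamma\in G(C)$.
We denote by $B$ the $t$-adic completion of $O_C\otimes_kA^\perf$, so that
$B[1/t]$ is a Banach space over $K$. If $z_A\in G_0(A)$ is the tautological
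point, we have a homomorphism
\begin{equation}\label{Eq:xi}
\xi:R[[x]]\to B,\qquad \xi(f)=f(\gamma+\psi(z_A)).
\end{equation}
Modulo $t^N$ it takes values in $E\otimes_kA^{1/p^e}$ for some finite
$k$-subalgebra $E\subset O_C/t^N$ and some $e$. A vector over $R$ is called
primitive if it is non-zero modulo $t$.

The \emph{limit ideal} of a family $P$ in $G(C)$ is the ideal of all $f$ with
$\lim v(f(P))=\infty$.

\begin{lemma}\label{Le:limit}
Let $P=\gamma+\psi(z)+\varepsilon$, where $\gamma\in G(C)$, where $z$ is a
Gauss family with locus $Z$, and where $\lim v(\varepsilon)=\infty$.

\smallskip\noindent
(a) The limit ideal of $P$ in $R[[x]]$ is $\Ker\xi$. It vanishes at
$\gamma+\psi(z)$.

\smallskip\noindent
(b) Let $b_1,\ldots,b_r\in R[[x]]$ be linearly independent modulo $\Ker\xi$.
There is $M\in\QQ$ such that almost everywhere we have
$v(\sum c_jb_j(P))\le M$ for all primitive $c\in R^r$.
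\end{lemma}

\begin{proof}
Evaluation at $z$ sends $\xi(f)$ to $f(\gamma+\psi(z))$. So $\Ker\xi$
vanishes at this point and lies in the limit ideal. The other inclusion is
the case $r=1$ of (b).

All norms on $K^r$ are equivalent. Hence there is $N$ such that
$\xi(\sum c_jb_j)\notin t^NB$ for all primitive $c$. Modulo $t^N$ these
elements lie in $E\otimes_kU$ for fixed finite-dimensional subspaces
$E\subset O_C/t^N$ and $U\subset A^\perf$. The space $E$ has a basis $(e_i)$
with distinct valuations smaller than $v(t^N)$. By (ii) the space $U$ also
has a basis with distinct valuations, and these tend to zero because $z$ is a
Gauss family. Thus $v(f(z))$ tends to zero uniformly for
$f\in U\setminus\{0\}$. It follows that for non-zero $\sum e_i\otimes f_i$
the sum $\sum e_if_i(z)$ has a single term of least valuation, and that this
valuation is smaller than $v(t^N)$. Since $\varepsilon\equiv0$ modulo $t^N$
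we can take $M=v(t^N)$.
\end{proof}

By Corollary \ref{Co:gauss} the lemma applies to every family in an
admissible subgroup. The resulting $\gamma$ and $\varepsilon$ need not be
algebraic over $K$.

\section{Constant subgroups}

We write $\omega_H$ for the invariant differential forms on $H$.

\begin{lemma}\label{Le:forms}
Let $A$ be a normal complete noetherian local $k$-algebra with residue
field $k$ and field of fractions $L$, and let $z\in G_0(A)$. There are a
connected $p$-divisible group $H$ over $k$, a finite homomorphism
$i:H\to G_0$, a point $z'\in H(A)$ with $i(z')=z$, and $c\ge0$ such that
\[
z'^*:\omega_H\otimes_kL^{p^c}\to\Omega^1_L
\]
is injective.
\end{lemma}

\begin{proof}
We start with a triple $(H,i,z')$ in which $\dim H$ is minimal. Assume that
the kernel $N$ of $\omega_H\to\Omega^1_L$ is not zero. It is stable under
the Cartier operator. So its annihilator in $\Lie H$ is a $p$-Lie algebra,
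which corresponds to a proper subgroup $S$ of the Frobenius kernel of $H$.
The image of $\omega_{H/S}$ in $\omega_H$ is $N$. Hence the coordinates of the
image of $z'$ in $H/S$ have differential zero, and they lie in
$A\cap L^p=A^p$. Their $p$-th roots give a point of $H_1=(H/S)^{(1/p)}$. It
maps to $z'$ under the isogeny $H_1\to H$ deduced from $H/S\to H^{(p)}$,
which has degree greater than one. We replace $H$ by $H_1$ and repeat.

Suppose that this does not stop. The contravariant Dieudonn\'e modules of
$H,H_1,H_2,\ldots$ form a strictly increasing chain of lattices
$M\subset M_1\subset\ldots$ in $M\otimes\QQ$. Since $W(k)$ is complete, the
maximal divisible submodule $D$ of their union is a non-zero isocrystal. Let
$Q\ne0$ be the quotient of $H$ with Dieudonn\'e module $D\cap M$. For each
$n$ the map $H_j\to Q$ is divisible by $p^n$ if $j$ is large. So the image
of $z'$ lies in $\bigcap_np^nQ(A)=0$. Then $z'$ lies in the reduced kernel of
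$H\to Q$, which contradicts the minimality.

We may thus assume that $\omega_H\to\Omega^1_L$ is injective. The dimension
of the $L^{p^c}$-span of the image is non-decreasing in $c$, hence
eventually constant. Expressing a $k$-basis in terms of a maximal
independent subset, we see that the remaining relations are defined over
$\bigcap_cL^{p^c}$. This field is $k$, since its non-zero elements have
trivial divisor and so lie in $\bigcap_cA^{p^c}$. Hence no relations remain.
\end{proof}

\begin{prop}\label{Pr:const}
Let $Z$, $\gamma$ and $\xi$ be as in \eqref{Eq:xi}. Assume that the formal
subscheme defined by $I=\Ker\xi$ has trivial stabiliser. Then there are a
connected $p$-divisible group $H$ over $k$ and a finite homomorphism
$i:H\to G_0$ whose image contains $Z$, such that $\psi\circ i$ has
coefficients in $\OOO(H)$. Thus
\[
h=\psi\circ i:H_R\to G
\]
is a finite homomorphism of formal groups.
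\end{prop}

\begin{proof}
We replace $A$ by its normalisation, which does not change $I$, and we choose
$H$, $i$, $z'$ and $c$ for $z_A$ by Lemma \ref{Le:forms}. Let
$H_e=\Spf\OOO(H)^{1/p^e}$ and $A_e=A^{1/p^e}$, and let $z_e\in H_e(A_e)$ be the
point induced by $z'$. Let $N_e$ be the supremum of all $N$ such that
$\psi\circ i$ modulo $t^N$ has coefficients in $\OOO(H_e)$. If some $N_e$ is
infinite, the proposition holds with $H_e$ in place of $H$; the map $h$ is
finite because it is so modulo $t$.

Assume that all $N_e$ are finite. By \eqref{Eq:growth} they grow
exponentially, so the differences $N_e-N_{e-1}$ are unbounded. We fix
$M\ge1$. We choose $e$ with $N_e-N_{e-1}\ge M$, so large that $\xi$ modulo
$t^M$ takes values in $O_C/t^M\otimes A_{e-c}$.

Modulo $t^{N_e}$ the series $\psi\circ i$ is a homomorphism
$\psi_e:H_e\to G$. For $N\le N_e$ its differential vanishes modulo $t^N$ if
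and only if its coefficients modulo $t^N$ lie in $\OOO(H_e)^p=\OOO(H_{e-1})$,
that is, if and only if $N\le N_{e-1}$. Let $(\omega_j)$ and $(\omega'_l)$ be
bases of $\omega_G$ and $\omega_{H_e}$. We obtain
\[
\psi_e^*\omega_j=t^{N_{e-1}}\sum_lw_{jl}\,\omega'_l
\]
with $w_{jl}\in R$ not all divisible by $t$.

Let $(D_j)$ be the basis of $\Lie G$ dual to $(\omega_j)$, and let $f\in I$.
We differentiate the equation $f(\gamma+\psi_e(z_e))=0$ in
$O_C/t^{N_e}\otimes A_e$ with respect to the second factor. Since the
$\omega_j$ are invariant under translation by $\gamma$, division by
$t^{N_{e-1}}$ gives
\[
\sum_l\xi\Bigl(\sum_jw_{jl}D_jf\Bigr)\,z_e^*\omega'_l=0
\quad\text{in}\quad O_C/t^M\otimes\Omega^1_{L^{1/p^e}}.
\]
The coefficients lie in $O_C/t^M\otimes A_e^{p^c}$, and the forms
$z_e^*\omega'_l$ are linearly independent over $A_e^{p^c}$ by the choice of
$c$. So all coefficients vanish. Taking a suitable $l$ we find a primitive
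$w\in\Lie G$ with $\xi(wf)\in t^MB$ for all $f\in I$.

Let $f_1,\ldots,f_r$ generate $I$. As $M$ was arbitrary, the $K$-linear map
\[
\Lie G\otimes K\to B[1/t]^r,\qquad w\mapsto(\xi(wf_1),\ldots,\xi(wf_r))
\]
is not bounded below. Its source has finite dimension, so it has a non-zero
kernel. An element of the kernel in $\Lie G$ preserves $I$. This contradicts
Lemma \ref{Le:stab} (b).
\end{proof}

\section{Finitely generated modules}\label{Se:fg}

We view $O_C[[s]]$ as an $R$-algebra by $t\mapsto s$. For $x\in G_0(C)$ let
$\psi_s(x)\in G(O_C[[s]])$ be the point obtained by substituting $s$ for $t$
in the series $\psi$.

\begin{df}
Let $Y\subset G$ be a formal subscheme. A point $x\in G_0(C)$ is horizontal
for $Y$ if $\psi_s(x)$ is a point of $Y$.
\end{df}

The horizontal points are the $C$-valued points of a reduced closed subscheme
$Z(Y)\subset G_0$. It is defined by the coefficients of the series
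$f\circ\psi\in k[[x]]^\perf[[t]]$ for $f$ in the ideal of $Y$.

For a family $\varepsilon$ in $G(C)$ we call the formal subscheme defined
by all $f\in R[[x]]$ with $f(\varepsilon)=0$ the \emph{closure} of
$\varepsilon$. It contains $\varepsilon$ because its ideal is finitely
generated.

\begin{prop}\label{Pr:horiz}
Let $\Lambda\subset G(K)$ be a free $\ZZ_p$-module of finite rank, and let
$\varepsilon$ be a family in $\Lambda$ with limit $0$ and closure $Y$. Every
point of $Y(C)$ is the image under $\psi$ of a point which is horizontal for
$Y$.
\end{prop}

\begin{proof}
For each $n$ we have $\varepsilon=p^n\varepsilon_n$ for a unique family
$\varepsilon_n$ in $\Lambda$. Let $Y_n$ be its closure. The map
$\OOO(Y_n)\to\OOO(Y_{n+1})$ induced by $[p]$ is finite and injective, so
$Y_{n+1}(C)\to Y_n(C)$ is surjective. Hence a given point $y_0\in Y(C)$
extends to a compatible system of points $y_n\in Y_n(C)$. By
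\eqref{Eq:cover} there is $x\in G_0(C)$ with $y_n=\psi(p^{-n}x)$ for all $n$.
We claim that $x$ is horizontal.

Let $f$ be in the ideal of $Y$, and let $f_n=f\circ[p^n]_G$. This is a power
series over $k$ in $t$ and the $p^n$-th powers of the coordinates. A point
$\lambda\in G(K)$ is a tuple of series $\lambda(t)$. If
$f_n(t,\lambda(t))=0$, the substitution of $t+u$ for $t$ gives
\[
f_n(t+u,\lambda(t))\equiv0\mod u^{p^n},
\]
since $\lambda(t+u)^{p^n}\equiv\lambda(t)^{p^n}$. This congruence is a system
of equations over $R$ for $\lambda$. It holds for $\varepsilon_n$, hence on
$Y_n$, and so for $y_n$. We have $\psi_{t+u}(p^{-n}x)\equiv y_n$ modulo $u$.
Therefore in $O_C[[u]]$ we get
\[
f(t+u,\psi_{t+u}(x))=f_n(t+u,\psi_{t+u}(p^{-n}x))
\equiv f_n(t+u,y_n)\equiv0\mod u^{p^n}
\]
for all $n$. Since $s\mapsto t+u$ is an isomorphism
$O_C[[s]]\cong O_C[[u]]$, the claim follows.
\end{proof}

\section{Division points}\label{Se:proof}

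We first show that a family in an admissible subgroup can be moved onto the
zero set of its limit ideal by small translations from a finitely generated
module.

\begin{lemma}\label{Le:alg}
Let $P$ be a family in an admissible subgroup of $G(\bar K)$. Assume that
the formal subscheme defined by its limit ideal has trivial stabiliser. Then
\[
P=\gamma+\psi(z)+\varepsilon,
\]
where $\gamma\in G(\bar K)$, where $z$ is a Gauss family, and where
$\varepsilon$ is a family with limit $0$ in a free $\ZZ_p$-submodule of
$G(\bar K)$ of finite rank.
\end{lemma}

\begin{proof}
Let $P=\psi(x)$ with $x$ in $V\subset V^+$, where $V^+$ is stable and
$\psi(V)\subset G(\bar K)$. By Corollary \ref{Co:gauss}, $x$ is the sum of a
Gauss family and a bounded family in $V^+$. By Lemma \ref{Le:limit} and
Proposition \ref{Pr:const} the Gauss family lies in $i(H(C))$, where
$h=\psi\circ i$ is a finite homomorphism over $R$. Hence the image of $x$ in
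$V/(V\cap i(H(C)))$ is bounded. So we can write $x=i(x_1)+x_2$ with $i(x_1)$
in $V$ and $x_2$ bounded in $V$.

Since $h$ is finite and $h(x_1)$ lies in $G(\bar K)$, the family $x_1$ lies in
\[
W=H(\bar K)\cap i^{-1}(V^+).
\]
This space has finite dimension because $i$ is injective on $C$-valued
points, and it is preserved by $\theta$. Thus
$W^+=\End(H)\cdot W\subset H(\bar K)$ is stable. A second application of
Corollary \ref{Co:gauss} gives $x_1=z_1+b$ with $z_1$ a Gauss family and $b$
bounded in $W^+$. Then $z=i(z_1)$ is a Gauss family, and
\[
P-\psi(z)=h(b)+\psi(x_2)
\]
lies in a finitely generated $\ZZ_p$-module $\Lambda\subset G(\bar K)$. Let
$\gamma$ be its limit. The remainder $\varepsilon$ lies in $p^n\Lambda$ for
each $n$, and this module is free for large $n$.
\end{proof}

\begin{prop}\label{Pr:sum}
Let $P$ be a family in an admissible subgroup, with closure $X$, and let $X_0$
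be defined by its limit ideal. Assume that $P=y+\varepsilon$, where $y$ is a
family in $X_0(C)$ and $\varepsilon$ is a family in $G(K)$ with limit $0$ and
closure $Y$. Then $X$ is the schematic image of the sum map
$X_0\times_RY\to G$.
\end{prop}

\begin{proof}
A function which vanishes on the image vanishes at $P$. Conversely let
$f(P)=0$. We write $\OOO(X_0)=\prod Re_\alpha$, and we expand the pullback of
$f$ under the sum map $X_0\times G\to G$ as
\[
F=\sum_\alpha e_\alpha F_\alpha\in\OOO(X_0)[[x]],\qquad F_\alpha\in R[[x]].
\]
We have to show that $F_\alpha(\varepsilon)=0$ for all $\alpha$. Let
$F_{\alpha_1},\ldots,F_{\alpha_r}$ generate the ideal of all $F_\alpha$. Then
$F=\sum_jb_jF_{\alpha_j}$ with $b_j\in\OOO(X_0)[[x]]$, where the coefficient of
$e_{\alpha_l}$ in $b_j$ is $1$ for $l=j$ and $0$ otherwise. In particular the
constant terms of the $b_j$ are linearly independent in $\OOO(X_0)$. Let
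$\bar b_j\in R[[x]]$ lift them.

If the vector $(F_{\alpha_j}(\varepsilon))_j$ is not zero, we divide it by an
entry of least valuation. Since $\varepsilon$ is $K$-rational we get a family
$c$ of primitive vectors in $R^r$ with $\sum c_jb_j(y,\varepsilon)=0$. The
difference $b_j(y,\varepsilon)-\bar b_j(P)$ has valuation at least
$v(\varepsilon)$. So $v(\sum c_j\bar b_j(P))$ tends to infinity, which
contradicts Lemma \ref{Le:limit} (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1}]
By Lemma \ref{Le:adm} it suffices to treat a group $G$ over $R$ with an
admissible subgroup $\Gamma$. We enlarge $K$ so that the ideal of $X$ comes
from a formal subscheme over $R$, again denoted by $X$. By Lemma
\ref{Le:stab} (a) we may pass to a quotient of $G$ and assume that $X$ has
trivial stabiliser. This property is preserved when $K$ is enlarged, since the
stabiliser and its flat part commute with finite extensions of $R$. We will
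find $\gamma$, $H$, $h$ and $Z$ with $\pi$ the identity.

Since $X$ is irreducible and $X\cap\Gamma$ is dense, there is an ultrafilter on
$X\cap\Gamma$ which contains all non-empty open subsets. The tautological
family $P$ has closure $X$. We enlarge $K$ so that the limit ideal of $P$ in
$\bar K\otimes R[[x]]$ comes from a formal subscheme $X_0$ over $R$. Let
$\rho:G\to G'$ and $X_0=\rho^{-1}(X_0')$ be given by Lemma \ref{Le:stab} (a).

We claim that $\rho$ is an isomorphism. The ideal of $X_0'$ is the limit ideal
of $\rho(P)$. Lemma \ref{Le:alg} gives
\begin{equation}\label{Eq:dec}
\rho(P)=\gamma+\psi(z)+\varepsilon',
\end{equation}
and $\gamma+\psi(z)$ lies in $X_0'$ by Lemma \ref{Le:limit} (a). We lift a basis
of the free module containing $\varepsilon'$ to $G(\bar K)$, and we enlarge $K$
so that the lifted points and $\gamma$ are rational. Then $\varepsilon'$ lifts to
a family $\varepsilon$ with limit $0$ in a free module
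$\Lambda\subset G(K)$, and $P-\varepsilon$ lies in $X_0$. Let $Y$ be the closure
of $\varepsilon$. By Proposition \ref{Pr:sum}, $X$ is the schematic image of
$X_0\times Y$. The flat group $\Ker\rho$ stabilises $X_0$, hence it stabilises
$X$, and so it is zero. This proves the claim.

We now identify $G$ with $G'$ and translate by $-\gamma$, so that
\eqref{Eq:dec} reads $P=\psi(z)+\varepsilon$. By Lemma \ref{Le:limit} (a) the
ideal of $X_0$ consists of all $f$ such that $f\circ\psi$ vanishes in
$A_z^\perf[[t]]$. Thus $z$ is horizontal for $X_0$. By Proposition
\ref{Pr:horiz} we have $\varepsilon=\psi(z')$ with $z'$ horizontal for $Y$. Since
$X_0+Y\subset X$, the family $z+z'$ is horizontal for $X$, and its image under
$\psi$ is $P$.

It follows that the ideal $I$ of $X$ is the intersection of the kernels of the
maps
\[
R[[x]]\to\OOO(Z_j)^\perf[[t]],\qquad f\mapsto f\circ\psi,
\]
where $Z_j$ runs through the irreducible components of $Z(X)$. As $I$ is prime,
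it equals one of these kernels, say for $Z_1$. We apply Proposition
\ref{Pr:const} to $Z_1$ and the point $0$. It gives $i:H\to G_0$ and a finite
homomorphism $h=\psi\circ i$. Let $Z$ be the reduced inverse image of $Z_1$ under
$i$. The map $Z\to Z_1$ is finite, radicial and surjective, so $Z$ is integral and
has the same perfection as $Z_1$. Hence $I$ is the kernel of the finite
homomorphism $R[[x]]\to\OOO(Z)[[t]]$ induced by $h$. This means that
$X(\bar K)=h(Z(\bar K))$, and the theorem is proved.
\end{proof}

\end{document}
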